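\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,microtype}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sub}{\mathsf{S}}
\newcommand{\Ed}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dynamic Membership in Visibly Pushdown Languages]{A Dichotomy for Dynamic Membership in Visibly Pushdown Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the dynamic membership problem for a fixed language $L$, a word is modified one symbol at a time, and queries ask whether it currently belongs to $L$. We classify all visibly pushdown languages with respect to this problem. Each of them either has a deterministic algorithm with polylogarithmic worst-case time per operation, or is hard for online Boolean matrix-vector multiplication (OMV). In the second case the OMV conjecture excludes time $n^{1/2-\epsilon}$, and a polynomial lower bound already follows if OMV has no almost quadratic algorithm. We prove the dichotomy for substitutions alone, and for substitutions together with insertions and deletions. The two dividing lines are different, and both are decidable. The second one also separates polynomial time from NP-hardness under randomized reductions for membership of words given by straight-line programs.
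\end{abstract}

\maketitle

\section{Introduction}

\subparagraph{Dynamic membership}
Fix a language $L\subseteq\Sigma^*$. A dynamic membership algorithm for $L$ stores a word $w$, applies updates to it, and tells on request whether $w\in L$. Its \emph{latency} is the worst-case time of one operation, as a function of the word length $n$. We consider two standard sets of updates. In the \emph{substitution model} $\Sub$, an update overwrites the symbol at a given position. In the \emph{edit model} $\Ed$, it may also insert or delete a symbol. Every regular language has latency $\bigO(\log n)$ in both models, and much finer classifications are known for substitutions~\cite{FMS97,AJP21}.

\subparagraph{Visibly pushdown languages}
Visibly pushdown languages~\cite{AM04} extend the regular languages to words with brackets, such as XML documents and program traces. Ganardi, Jachiet, Lohrey and Schwentick~\cite{GJLS22} proved that all of them have constant latency in the two-way sliding window model, where updates take place only at the ends of the word. An update at an end creates or destroys at most one matched pair of brackets. An update in the interior can give almost every bracket a new partner.

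For the Dyck languages, Frandsen et al.~\cite{FHMRS95} overcame this difficulty in 1995 and obtained polylogarithmic latency. Algorithms for regular tree languages~\cite{BPV04,ABJP25} do not face it, because their updates change the tree only locally. For an arbitrary visibly pushdown language, we are not aware of a polynomial improvement over parsing the word again. Amarilli, Barloy, Jachiet and Paperman~\cite[Section~7]{ABJP25} name dynamic membership for this class as a question for future work.

\subparagraph{Content of the paper}
We determine which visibly pushdown languages admit polylogarithmic latency, assuming that online matrix-vector multiplication (OMV) has no almost quadratic algorithm. The answer is phrased in terms of two congruences on well-nested words. The first is the syntactic congruence $\sim_L$. The second, the \emph{generic congruence} $\approx_L$, identifies $z$ and $z'$ if the length pairs $(|p|,|s|)$ of all $p,s$ that distinguish $pzs$ from $pz's$ lie on finitely many lines. In Section~\ref{sec-cong} we divide congruences into \emph{tame} and \emph{wild} ones by a single algebraic condition.

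\begin{theorem}\label{thm-main}
Let $L$ be a visibly pushdown language.
\begin{enumerate}[(a)]
\item If $\approx_L$ is tame, then $L$ has a deterministic $\Sub$-algorithm with latency $\bigO(\log^6 n)$. Otherwise $L$ is OMV-hard in model $\Sub$.
\item If $\sim_L$ is tame, then $L$ has a deterministic $\Ed$-algorithm with latency $\bigO(\log^6 n)$. Otherwise $L$ is OMV-hard in model $\Ed$.
\item If $\sim_L$ is tame, then membership in $L$ of a word given by a straight-line program is in $\mathsf P$. Otherwise it is not in $\mathsf{BPP}$, unless $\mathsf{NP}=\mathsf{RP}$.
\end{enumerate}
The algorithms in (a) and (b) are initialized in time $\bigO(n\log^6 n)$. Tameness of $\sim_L$ and of $\approx_L$ is decidable from an automaton for $L$.
\end{theorem}

OMV-hardness is the existence of a reduction, specified in Section~\ref{sec-model}. The reductions are unconditional, but the lower bounds drawn from them are conditional. The OMV conjecture~\cite{HKNS15} says that OMV in dimension $m$ needs time $m^{3-o(1)}$, and it excludes latency $n^{1/2-\epsilon}$ for every hard language. Some hinted variants of this conjecture were recently refuted~\cite{AVW26}, so we stress that the dichotomy does not depend on the exponent~$3$. Any exponent above $2$ yields a polynomial lower bound. Table~\ref{table-results} gives an overview.

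\begin{table}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
 & substitutions & edits & compressed words\\ \hline
relevant congruence & $\approx_L$ & $\sim_L$ & $\sim_L$\\ \hline
tame & $\bigO(\log^6 n)$ & $\bigO(\log^6 n)$ & in $\mathsf P$\\ \hline
wild & $n^{\Omega(1)}$ & $n^{\Omega(1)}$ & not in $\mathsf{BPP}$\\
assuming & weak OMV & weak OMV & $\mathsf{NP}\neq\mathsf{RP}$
\end{tabular}
\bigskip
\caption{The three dichotomies. Under the full OMV conjecture, both entries $n^{\Omega(1)}$ become $n^{1/2-o(1)}$.}
\label{table-results}
\end{table}

The following example shows why two congruences are needed. With opening brackets $c_0,c_1$ and closing brackets $r_0,r_1$, let
\[
L_0=\{c_{\alpha_1}\cdots c_{\alpha_k}\,r_{\beta_k}\cdots r_{\beta_1} : k\ge 0,\ \alpha_i\beta_i=0 \text{ for all } i\}.
\]
Under substitutions $L_0$ is easy, since position $i$ only ever has to be compared with position $n+1-i$. Insertions and deletions can slide one half of the word along the other, and this makes $L_0$ hard. The language $\$^*L_0$, for a new letter $\$$ that is not a bracket, is hard already under substitutions. Theorem~\ref{thm-main} says that the combination seen here, a disjointness test and room to slide, is the only obstacle to polylogarithmic latency.

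Section~\ref{sec-cong} shows that a wild congruence can express a disjointness test, whereas for a tame one the effect of $k$ nested bracket pairs can be found with $\bigO(\log k)$ string equality tests. Section~\ref{sec-edit} derives part (b). Section~\ref{sec-sub} proves part (a). There the algorithm maintains the word only up to $\approx_L$, and recovers the missing information from a graph of bounded width that follows the exceptional lines. Part (c) is proved in Section~\ref{sec-slp}.

\subparagraph{Related work}
Our data structure has the same outer shape as that of Frandsen et al.~\cite{FHMRS95}: a balanced tree of reduced words, which are compared by the method of Mehlhorn, Sundar and Uhrig~\cite{MSU97}. Its nodes hold the descending and ascending lists that are also used in~\cite{GJLS22}. That paper contains an OMV lower bound for one deterministic context-free language. Clifford et al.~\cite{CGLS18} reduce OMV to dynamic pattern matching problems, and our way of laying out a matrix in a string is similar to theirs. In the parallel setting, Schmidt et al.~\cite{SSTVZ21} give a conditional lower bound for one context-free language, and visibly pushdown languages can be maintained in constant time with work $\bigO(n^{2+\epsilon})$~\cite{SST23}. Lohrey~\cite{Loh11} constructed a visibly pushdown language whose compressed membership problem is $\mathsf{PSPACE}$-complete.

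Congruences and algebras for visibly pushdown languages were developed in~\cite{AKMV05,CKL18}. The ratio between the lengths of the two sides of a context also plays a role in the work of G\"oller and Grosshans on $\mathsf{AC}^0$~\cite{GG24}. The alternative between disjointness and binary search with equality tests is modelled on the classification of regular languages by communication complexity, due to Tesson and Th\'erien~\cite{TT05}. Lemma~\ref{lem-eval} is an algorithmic form of the connection between locally trivial morphisms and unambiguous products~\cite{PST88,RS09}; we give a direct proof.

\section{Dynamic membership model}\label{sec-model}

We write $w[i:j]$ for the factor of $w$ between positions $i$ and $j$. An algorithm receives an initial word and may preprocess it. An $\Sub$-algorithm then supports $\mathsf{replace}(i,a)$ and $\mathsf{query}()$. An $\Ed$-algorithm also supports $\mathsf{insert}(i,a)$ and $\mathsf{delete}(i)$. As in~\cite{GJLS22}, $n$ is the largest length that the word has had so far, and algorithms run on a unit-cost RAM with word size $\bigO(\log n)$. The language is fixed, and constants may depend on it.

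\subparagraph{Online matrix-vector multiplication}
An instance of OMV consists of a matrix $M\in\{0,1\}^{m\times m}$ followed by $m$ vectors $V\in\{0,1\}^m$. Each Boolean product $MV$ is due before the next vector is revealed. Algorithms may fail with probability $1/3$.

We call $L$ \emph{OMV-hard} in a model if the following holds for some constant $c$. Every algorithm for $L$ in that model, with non-decreasing initialization time $I(n)$ and latency $t(n)$, yields an OMV algorithm that spends time
\[
\bigO\big((m^2+I(cm^2))\log m\big)\ \text{ on } M
\quad\text{and}\quad
\bigO\big(m\log^3 m\cdot t(cm^2)\big)\ \text{ on each vector.}
\]
The algorithm for $L$ may be randomized, with error probability $1/3$ per query.

The \emph{weak OMV hypothesis} states that, for some $\delta>0$, OMV cannot be solved in total time $\bigO(m^{2+\delta})$. It implies that no OMV-hard language has latency $\bigO(n^{\epsilon})$ and initialization time $\bigO(n^{1+\epsilon})$ with $\epsilon<\delta/2$. The \emph{OMV conjecture} makes the same statement for every $\delta<1$. The conjecture is unchanged if polynomial preprocessing of $M$ is free~\cite{HKNS15}. Hence it excludes latency $\bigO(n^{1/2-\epsilon})$ after any polynomial initialization.

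\subparagraph{Visibly pushdown automata}
The alphabet $\Sigma$ is partitioned into \emph{calls} $\Sigma_c$, \emph{returns} $\Sigma_r$ and \emph{internal letters}. In a word, calls and returns are \emph{matched} like opening and closing brackets, regardless of their names. Those without a partner are \emph{pending}. Let $W$ be the set of \emph{well-nested} words, those with no pending letter. Each word has a unique \emph{canonical factorization} of the form $(W\Sigma_r)^*\,W\,(\Sigma_cW)^*$, in which the displayed calls and returns are the pending ones.

A deterministic visibly pushdown automaton pushes one symbol when it reads a call and pops one when it reads a return. It inspects the stack only on returns. A return read on the empty stack notices this and leaves the stack empty. Acceptance is by final state. These automata accept exactly the visibly pushdown languages~\cite{AM04}. For the rest of the paper, $L$ is accepted by such an automaton $\A$ with state set $Q$.

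For $g\in\Sigma^*$, let $\phi(g)\colon Q\to Q$ send $q$ to the state that $\A$ reaches on $g$ from state $q$ with empty stack. The \emph{type} of $g$ consists of $\phi(g)$ and two bits that tell whether $g$, taken by itself, has a pending call and whether it has a pending return. A factor $g$ of a word $w$ is \emph{closed} if none of its letters is matched with a letter outside $g$. Well-nested factors are closed.

\begin{lemma}\label{lem-closed}
In a run on $w$ that starts with empty stack, a closed factor $g$ changes the state by $\phi(g)$, and the rest of the run does not see its effect on the stack. If $g$ is replaced by a word of the same type, then the new factor is closed, and neither the matching of the other letters nor membership in $L$ changes.
\end{lemma}

\begin{proof}
If $g$ has a pending return, then the stack is empty when $g$ is entered, since $g$ is closed. Otherwise the old stack is not inspected during $g$. If $g$ has a pending call, then the suffix after $g$ has no pending return, so it never inspects the stack left by $g$. Otherwise $g$ leaves the stack unchanged. The same case distinction applies to every word of the same type.
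\end{proof}

\section{Tame and wild congruences}\label{sec-cong}

A \emph{context} is a pair of words $(u,v)$ with $uv\in W$. For $z\in W$, we have $uzv\in W$ if and only if $(u,v)$ is a context. By a \emph{congruence} we mean an equivalence $\equiv$ of finite index on $W$ such that $z\equiv z'$ implies $uzv\equiv uz'v$ for all contexts $(u,v)$.

A subset of $\N^2$ is \emph{thin} if it is covered by finitely many lines. For $z,z'\in W$ let
\[
\Delta(z,z')=\{(|p|,|s|) : p,s\in\Sigma^*,\text{ exactly one of $pzs$ and $pz's$ is in } L\}.
\]
We define $z\sim_L z'$ if $\Delta(z,z')$ is empty, and $z\approx_L z'$ if it is thin. Both relations are congruences. Indeed, $\Delta(z,z'')\subseteq\Delta(z,z')\cup\Delta(z',z'')$ and $\Delta(uzv,uz'v)+(|u|,|v|)\subseteq\Delta(z,z')$. The index is finite because $\phi(z)=\phi(z')$ implies $z\sim_L z'$.

Let $\equiv$ be a congruence and $H=W/{\equiv}$. Fix a set $Z\subseteq W$ of representatives, and write $\bar z$ for the representative of $z$. We regard the finite sets $A=\Sigma_cZ$ and $B=Z\Sigma_r$ as alphabets. For $x=a_1\cdots a_k\in A^k$ and $y=b_1\cdots b_k\in B^k$ define
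\[
h(x,y)\colon H\to H,\qquad [z]\mapsto[a_1\cdots a_k\,z\,b_k\cdots b_1].
\]
Identifying such pairs $(x,y)$ with words over $A\times B$, we obtain a morphism $h$ from $(A\times B)^*$ onto a finite monoid $\M$ of maps, with product $fg=f\circ g$.

We call $\equiv$ \emph{tame} if for all idempotents $e\in\M$, all $k$, all $x_0,x_1\in A^k$ and all $y_0,y_1\in B^k$,
\begin{equation}\label{eq-tame}
h(x_0,y_0)=h(x_0,y_1)=h(x_1,y_0)=e\quad\Longrightarrow\quad e\,h(x_1,y_1)\,e=e.
\end{equation}
Otherwise $\equiv$ is \emph{wild}. This does not depend on the choice of $Z$.

For the syntactic congruence of a Dyck language with at least two bracket types, $\M$ consists of the identity $1$ and a zero. For each $x$ there is at most one $y$ with $h(x,y)=1$, so the congruence is tame. For $\sim_{L_0}$ and for $\approx_{\$^*L_0}$, condition~\eqref{eq-tame} fails with $x_i=c_i\bar\eps$ and $y_j=\bar\eps r_j$. On the other hand, if $pzs\in L_0$ for a nonempty $z\in W$, then $|p|=|s|$. So $\approx_{L_0}$ identifies all nonempty words and is tame.

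\begin{lemma}\label{lem-dec}
Given $\A$, one can decide whether $\sim_L$ is tame and whether $\approx_L$ is tame.
\end{lemma}

\begin{proof}
We compute $\phi(W)$ by saturation, with a witness word for each element. Let $\#$ be a new internal letter. For $z,z'\in W$, a product construction gives a visibly pushdown automaton for
\[
K(z,z')=\{p\#s : pzs\in L,\ pz's\notin L\}.
\]
After tagging the letters to the right of $\#$, Parikh's theorem applied to $K(z,z')$ and $K(z',z)$ shows that $\Delta(z,z')$ is effectively semilinear. It is thin if and only if no linear component has two linearly independent periods. So for both congruences we can compute $H$ and the values of $h$ on letters. The quadruples $(h(x_i,y_j))_{i,j\in\{0,1\}}$ form the submonoid of $\M^4$ generated by those with $k=1$. We compute this submonoid and check~\eqref{eq-tame}.
\end{proof}

\subsection{Wild congruences}

Given words $u_0,u_1,v_0,v_1$ and $\alpha,\beta\in\{0,1\}^k$, we write
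\[
u_\alpha=u_{\alpha_1}\cdots u_{\alpha_k},\qquad v_\beta=v_{\beta_k}\cdots v_{\beta_1},\qquad \langle\alpha,\beta\rangle=\textstyle\sum_i\alpha_i\beta_i .
\]

\begin{lemma}\label{lem-pattern}
If $\equiv$ is wild, then there are nonempty words $u_0,u_1,v_0,v_1$ with $|u_0|=|u_1|$ and $|v_0|=|v_1|$, and well-nested words $z_0\not\equiv z_1$, with the following property. For all bit strings $\alpha,\beta$ of equal length, $u_\alpha z_0v_\beta$ is well-nested, and if $\langle\alpha,\beta\rangle\le1$ then $u_\alpha z_0v_\beta\equiv z_{\langle\alpha,\beta\rangle}$.
\end{lemma}

\begin{proof}
Take a violation of~\eqref{eq-tame}; it has $k\ge1$. Put $f=e\,h(x_1,y_1)\,e$, so that $f\ne e$ and $ef=fe=f$. For $i,j\in\{0,1\}$ let
\[
X_i=x_0\,x_i\,x_{1-i}\,x_0,\qquad Y_j=y_0\,y_j\,y_0\,y_{1-j}.
\]
Then $h(X_i,Y_j)$ is $f$ if $i=j=1$ and $e$ otherwise. Let $u_i\in\Sigma^*$ be the concatenation of the letters of $X_i$, and let $v_j$ be the concatenation of the letters of $Y_j$ in reverse order. Their lengths do not depend on $i$ and $j$. Choose $\tau\in H$ with $e(\tau)\neq f(\tau)$, and words $z_0\in e(\tau)$ and $z_1\in f(\tau)$. Then $e([z_0])=[z_0]$ and $f([z_0])=[z_1]$, which gives the claim.
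\end{proof}

\subsection{Tame congruences}

The \emph{profile} of $\xi\in\M$ is the set of triples $(e,a,b)\in\M^3$ such that $e$ is idempotent and $ea\xi be=e$. We first show that few profiles determine a product. This holds for every finite monoid. We then use tameness to reduce profiles to string equality.

\begin{lemma}\label{lem-eval}
Let $h\colon\Gamma^*\to\M$ be a morphism to a fixed finite monoid. For $w\in\Gamma^*$ of length at most $n$, one can compute $h(w)$ in time $\bigO(\log n)$ by reading $\bigO(1)$ letters of $w$ and asking adaptively for the profiles of $\bigO(\log n)$ elements $h(w[i:j])$.
\end{lemma}

\begin{proof}
For a word $r$, let $E(r)$ be the set of idempotents in $\M h(r)\M$. These are the first components of the triples in the profile of $h(r)$. If $r'$ is a factor of $r$, then $E(r')\supseteq E(r)$. Call a factor $r$ of $w$ \emph{full} if $r\neq\eps$ and $E(r)=E(w)$. A factor of $w$ that contains a full factor is full.

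We describe a recursive procedure, which returns $1$ on the empty word. Let $k=|\M|$ and start with $r=w$. Repeat $k$ times: if $r$ is full, remove its shortest full prefix. Then repeat $k$ times: if $r$ is full, remove its shortest full suffix. Each removed block is found by binary search. It consists of one letter and a factor that is not full, and we evaluate the latter recursively. We arrive at $w=prs$, where $h(p)$ and $h(s)$ are known. If $r$ is not full, we evaluate it recursively too. If $r$ is full, we choose any $\xi\in\M$ with the same profile as $h(r)$ and return $h(p)\,\xi\,h(s)$.

The argument of a recursive call is empty or has a strictly larger set $E$. So the recursion has bounded depth and bounded branching, and the resource bounds follow.

It remains to justify the last case. Here $p=p_1\cdots p_k$ consists of $k$ full blocks. There are $0\le i<j\le k$ with $h(p_1\cdots p_i)=h(p_1\cdots p_j)$. Let $e$ be the idempotent power of $h(p_{i+1}\cdots p_j)$. Then $h(p)=a_1ea_2$ for some $a_1,a_2\in\M$, and $e\in E(p_j)=E(w)$. Symmetrically, $h(s)=a_3fa_4$ with an idempotent $f\in E(w)$. Put
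\[
\eta=ea_2\,h(r)\,a_3f,\qquad \eta'=ea_2\,\xi\,a_3f .
\]
It suffices to show $\eta=\eta'$. Since $h(w)=a_1\eta a_4$, both $e$ and $f$ lie in $\M\eta\M$. Finite monoids are stable~\cite{RS09}: $\eta\in e\M$ and $e\in\M\eta\M$ imply $e\in\eta\M$, and dually. So $e=\eta c$ and $f=d\eta$ for some $c,d$, and $de=d\eta c=fc$. The equation $\eta ce=e$ says that $(e,a_2,a_3fc)$ is in the profile of $h(r)$. Hence $\eta'ce=e$ as well. Using $\eta=e\eta$ and $\eta'=\eta'f$ we obtain
\[
\eta'=\eta'f=\eta'de\eta=\eta'fc\eta=\eta'ce\eta=e\eta=\eta.\qedhere
\]
\end{proof}

A partial length-preserving function on words is \emph{synchronous} if its graph is a regular language over the product alphabet. The next proof uses lexicographically least representatives, a standard device for rational equivalence relations~\cite{Joh86}.

\begin{lemma}\label{lem-equal}
Let $\equiv$ be tame, and let $e,a,b\in\M$ with $e$ idempotent. There are synchronous functions $g\colon A^*\to B^*$ and $g'\colon B^*\to B^*$ such that, whenever $|x|=|y|$, we have $ea\,h(x,y)\,be=e$ if and only if $g(x)$ and $g'(y)$ are defined and equal.
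\end{lemma}

\begin{proof}
Let $R$ be the regular language of all $(x,y)\in(A\times B)^*$ with $ea\,h(x,y)\,be=e$. We claim that
\begin{equation}\label{eq-rect}
(x_0,y_0),(x_0,y_1),(x_1,y_0)\in R\quad\Longrightarrow\quad(x_1,y_1)\in R.
\end{equation}
To see this, choose pairs with $h(x',y')=ea$ and $h(x'',y'')=be$, and apply~\eqref{eq-tame} to the words $x'x_ix''$ and $y'y_jy''$. With lexicographic minima, define
\[
g(x)=\min\{y_0:(x,y_0)\in R\},\qquad
g'(y)=\min\{y_0:\exists x_0\ (x_0,y),(x_0,y_0)\in R\}.
\]
Both functions are synchronous, because the lexicographic order is regular and regular languages are closed under Boolean operations and projections. If $(x,y)\in R$, then the two sets are nonempty and equal by~\eqref{eq-rect}. Conversely, if $g(x)=g'(y)=y_0$, then $(x_0,y_0),(x_0,y),(x,y_0)\in R$ for some $x_0$, and so $(x,y)\in R$.
\end{proof}

\section{Insertions and deletions}\label{sec-edit}

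\subsection{Upper bound}

Fix a tame congruence $\equiv$ with representatives $Z$. For any $w\in\Sigma^*$, let $\bar w$ be obtained by replacing each well-nested word in the canonical factorization of $w$ by its representative. We state the data structure for arbitrary $\equiv$, since Section~\ref{sec-sub} applies it to $\approx_L$.

\begin{theorem}\label{thm-infix}
A word $w$ can be maintained deterministically under replacements, insertions and deletions with latency $\bigO(\log^6n)$, such that for given $i,j$ one can compute
\begin{itemize}
\item the map $\phi(\overline{w[i:j]})$ in time $\bigO(\log^6n)$, and
\item the numbers of pending calls and returns of $w[i:j]$ in time $\bigO(\log n)$.
\end{itemize}
\end{theorem}

For $\sim_L$ we have $w\in L$ if and only if $\bar w\in L$, and the latter can be read off $\phi(\bar w)$. The initial word is loaded by $n$ insertions. So Theorem~\ref{thm-infix} gives the upper bound in Theorem~\ref{thm-main}(b).

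For the proof we use a \emph{string store}. It holds immutable strings and can create a one-letter string, concatenate two stored strings, and test two stored strings for equality. A \emph{step} is one such operation or one RAM instruction.

Write $\bar w=y\,z\,x$ with $y\in B^*$, $z\in Z$ and $x\in A^*$. A \emph{summary} of $w$ consists of $z$ and two AVL trees, whose leaves spell $x$ and the reversal of $y$ (as a word over $B$). Nodes are never modified, so they can be shared between trees. Splitting or concatenating such trees takes time $\bigO(\log n)$ and creates $\bigO(\log n)$ nodes.

A node holds the number of leaves below it and the value of $\phi$ on the corresponding factor of $\bar w$. By Lemma~\ref{lem-closed}, this value is a composition of the values at the children, and $\phi(\bar w)$ can be read off the summary.

A node also holds a table for each of the finitely many functions $g$ (in a tree over $A$) or $g'$ (in a tree over $B$) from Lemma~\ref{lem-equal}. We describe it for $g$. Take a partial DFA for the graph of $g$ in which every state lies on an accepting path. For states $q,q'$ and a word $x'$, at most one word $y'$ is such that $(x',y')$ leads from $q$ to $q'$, because $g$ is a function. Call it $g_{q,q'}(x')$. A node whose leaves spell $x'$ keeps all defined words $g_{q,q'}(x')$ in the string store. In particular it has $g(x')$ if that is defined. Moreover,
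\[
g_{q,q''}(x'x'')=g_{q,q'}(x')\,g_{q',q''}(x'')
\]
for any $q'$ for which the right side is defined, and the left side is undefined if there is no such $q'$. So a new node costs $\bigO(1)$ steps.

\begin{lemma}\label{lem-concat}
From summaries of words $w$ and $w'$ of length at most $n$, a summary of $ww'$ can be computed in $\bigO(\log^2n)$ steps.
\end{lemma}

\begin{proof}
Let $\bar w=yzx$ and $\bar w'=y'z'x'$. Write $x=x_1x_2$ and $y'=y_2y_1$, where $x_2$ and $y_2$ both have $\min(|x|,|y'|)$ letters over $A$ and $B$, respectively. Then $x_2y_2$ is a well-nested word. Its class is $h(x_2,y_2^{\mathsf R})([\eps])$, where $\mathsf R$ denotes reversal over $B$.

We compute $h(x_2,y_2^{\mathsf R})$ by Lemma~\ref{lem-eval}. To obtain a profile, we split the two aligned factors out of their trees and compare the strings at the roots as in Lemma~\ref{lem-equal}. This takes $\bigO(\log n)$ steps per profile. Thus we find the representative $t$ of $x_2y_2$ in $\bigO(\log^2n)$ steps.

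Since $\equiv$ is a congruence, a summary of $yz\,x_1\,t\,y_1\,z'x'$ is a summary of $ww'$. At least one of $x_1,y_1$ is empty. If both are, the three parts are $y$, $\overline{ztz'}$ and $x'$. If $x_1$ ends with the letter $cz''\in A$, we change that letter to $c\,\overline{z''tz'}$, and the parts are $y$, $z$ and $x_1x'$. If $y_1$ begins with $z''r\in B$, we change that letter to $\overline{ztz''}\,r$, and the parts are $yy_1$, $z'$ and $x'$. This needs a constant number of splits and concatenations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-infix}]
Store $w$ at the leaves of another AVL tree with immutable nodes. Each node holds the length and a summary of its factor. An update creates $\bigO(\log n)$ nodes, and every factor $w[i:j]$ is a concatenation of the factors of $\bigO(\log n)$ nodes. By Lemma~\ref{lem-concat}, updates and queries of the first kind take $\bigO(\log^3n)$ steps. The numbers of pending letters can be combined in constant time per node, which handles queries of the second kind.

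Mehlhorn, Sundar and Uhrig~\cite{MSU97} give a deterministic string store whose $k$-th operation takes time $\bigO(\log n\,(\log k\log^*k+\log n))$ on strings of length at most $n$. We keep $k$ polynomial in $n$ by rebuilding in phases. A phase that begins with length bound $n$ lasts $n$ operations. During it we build a second copy of the structure with a fresh string store. We first insert the at most $n$ letters that the word had when the phase began, reading them from the old version of the tree. We then replay the updates of the phase. With two background operations per real operation, the copy has caught up when the phase ends, and it takes over. Each copy undergoes $\bigO(n)$ operations. So a step takes time $\bigO(\log^2n\log^*n)$, and the latency is $\bigO(\log^6n)$.
\end{proof}

\subsection{Lower bound}

The following reduction serves both models. Let $\equiv$ be wild and take the words of Lemma~\ref{lem-pattern}. Let $a,b,c,d$ be integers with $a-d=b-c\ne0$, and let $p_i,s_i$ for $i\in\N$ be words of length $\bigO(i+1)$. Given $m$, put $N=m\cdot\max(|a|,|b|,|c|,|d|)$. For $0\le i\le m$, the $i$-th \emph{frame} consists of the three words
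\[
F_i=p_i\,u_0^{N-ia},\qquad F_i'=u_0^{N+ib}\,z_0\,v_0^{N+ic},\qquad F_i''=v_0^{N-id}\,s_i .
\]

\begin{lemma}\label{lem-omv}
The language $L$ is OMV-hard in a model if the following conditions hold.
\begin{enumerate}[(i)]
\item There is $L'\in\{L,\Sigma^*\setminus L\}$ such that, for all $i$, we have $p_izs_i\in L'$ if $z\equiv z_0$ and $p_izs_i\notin L'$ if $z\equiv z_1$.
\item Each word of the $i$-th frame can be turned into the corresponding word of a neighbouring frame by $\bigO(1)$ updates of the model, which can be computed in constant time.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the matrix and $V$ a vector. Put $\delta=a-d$ and $\theta_j=2|\delta|mj$. We define bit strings $\alpha,\beta$ of length $\theta_{m+1}$. For $1\le i,j\le m$, position $\theta_j+i\delta$ of $\alpha$ carries $M_{ij}$, and position $\theta_j$ of $\beta$ carries $V_j$. These positions are distinct and in range. All other bits are $0$. Consider the words
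\[
w(i,V)=F_i\,u_\alpha\,F_i'\,v_\beta\,F_i''=p_i\,u_{\alpha'}\,z_0\,v_{\beta'}\,s_i
\]
of length $\bigO(m^2)$, where $\alpha'=0^{N-ia}\alpha\,0^{N+ib}$ and $\beta'=0^{N-id}\beta\,0^{N+ic}$. The strings $\alpha'$ and $\beta'$ have equal length, and position $\theta_j$ of $\beta$ is aligned with position $\theta_j+i\delta$ of $\alpha$. So for $i\ge1$,
\[
\langle\alpha',\beta'\rangle=\textstyle\sum_jM_{ij}V_j .
\]
By Lemma~\ref{lem-pattern} and (i), $w(i,V)$ is in $L'$ if this sum is $0$, and outside $L'$ if it is $1$. Changing $i$ by one or changing one bit of $V$ takes $\bigO(1)$ updates; for the latter we use $|v_0|=|v_1|$.

We initialize the dynamic algorithm with $w(0,0^m)$. Larger sums are handled by random isolation, as in~\cite{VV86}. When a vector $V$ arrives, we perform $\bigO(\log m)$ rounds for each $\ell=1,\dots,\lceil\log_2m\rceil+1$. In a round, $V'$ is obtained by keeping each $1$ of $V$ independently with probability $2^{-\ell}$. We write $V'$ into the word, query $w(1,V'),\dots,w(m,V')$, and return to frame $0$. This takes $\bigO(m)$ operations. We output $(MV)_i=1$ if and only if $w(i,V')\notin L'$ in some round.

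Let $k=\sum_jM_{ij}V_j$. If $k=0$, the output is $0$. Otherwise take $\ell$ with $2^{\ell-1}\le k<2^\ell$. In a round for this $\ell$, exactly one of the $k$ terms survives with probability $k2^{-\ell}(1-2^{-\ell})^{k-1}\ge1/8$. Thus all $m^2$ output bits are correct with high probability. If the dynamic algorithm is randomized, we run $\bigO(\log m)$ independent copies and take majorities. This is sound because the sequence of operations does not depend on the answers.
\end{proof}

Suppose that $\sim_L$ is wild. Choose $p,s$ such that exactly one of $pz_0s$ and $pz_1s$ is in $L$, and let $p_i=p$ and $s_i=s$ for all $i$. Then (i) holds. Take $a=b=1$ and $c=d=0$. Passing to a neighbouring frame deletes one copy of $u_0$ and inserts another, so (ii) holds in model $\Ed$. This completes the proof of Theorem~\ref{thm-main}(b).

\section{Substitutions}\label{sec-sub}

In this section the congruence is $\approx_L$. The set $\Delta(z,z')$ depends only on $\phi(z)$ and $\phi(z')$. Hence the union of all $\Delta(z,z')$ with $z\approx_Lz'$ is thin. A line with infinitely many points in $\N^2$ has a direction vector in $\N^2$, and single points can be covered by lines of this kind. So there are finitely many such lines, with integer equations, whose set $T$ of points in $\N^2$ satisfies
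\begin{equation}\label{eq-T}
z\approx_Lz'\ \text{ and }\ (|p|,|s|)\notin T\quad\Longrightarrow\quad(pzs\in L\iff pz's\in L).
\end{equation}

\subsection{Lower bound}

Substitutions cannot move the encodings of the matrix and the vector. We shift the matching between them instead, by pumping the surrounding word in a suitable direction.

\begin{theorem}\label{thm-sub-lower}
If $\approx_L$ is wild, then $L$ is OMV-hard in model $\Sub$.
\end{theorem}

We use two facts about an arbitrary context-free language $K$. First, there are words $t_1,\dots,t_r$ such that $K\cap t_1^*\cdots t_r^*$ has the same Parikh image as $K$~\cite{BL81,GMM12}. Second, the set of all $(k_1,\dots,k_r)$ with $t_1^{k_1}\cdots t_r^{k_r}\in K$ is semilinear~\cite{GS64}.

\begin{proof}[Proof of Theorem~\ref{thm-sub-lower}]
Take the words of Lemma~\ref{lem-pattern}. As $z_0\not\approx_Lz_1$, one of the languages $K(z_0,z_1)$ and $K(z_1,z_0)$ from the proof of Lemma~\ref{lem-dec} has a set of length pairs $(|p|,|s|)$ that is not thin. Call it $K$. We tag the letters to the right of $\#$ and apply the two facts. The length pair is a linear function of the exponent vector. Since the image of the semilinear set is not thin, one of its linear components has periods $\pi_1,\pi_2$ whose images are linearly independent.

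The images of the vectors $\pi_1+\lambda\pi_2$, for $\lambda\in\N$, have pairwise different directions. Choose $\lambda$ such that the image $(\rho,\sigma)$ is parallel neither to $(|u_0|,|v_0|)$ nor to any line of $T$. Start at the base point of the component, add $\pi_1+\lambda\pi_2$ repeatedly, and discard finitely many initial terms. We obtain words $p_i\#s_i\in K$ with
\[
(|p_i|,|s_i|)=(|p_0|,|s_0|)+i(\rho,\sigma)\notin T\qquad\text{for all } i\in\N.
\]
By~\eqref{eq-T}, condition (i) of Lemma~\ref{lem-omv} holds. Each of $p_i$ and $s_i$ is a product of a fixed number of powers of fixed words, with exponents that are affine functions of $i$. (The factor that contains $\#$ has constant exponent $1$, and we cut it at $\#$.) Put
\[
a=\frac{\rho}{|u_0|},\qquad d=\frac{\sigma}{|v_0|},\qquad
b=\frac{(a-d)\,|v_0|}{|u_0|+|v_0|},\qquad c=-\frac{(a-d)\,|u_0|}{|u_0|+|v_0|}.
\]
Then $b-c=a-d$, which is nonzero by the choice of direction. Moreover, the lengths of $F_i$, $F_i'$ and $F_i''$ do not depend on $i$.

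Passing to the subsequence $(p_{\kappa i},s_{\kappa i})$ multiplies $a,b,c,d$ and the slopes of all other exponents by $\kappa$. So we may assume that every slope in the three frame words is an integer that is divisible by the lengths of all nonempty base words occurring there. When $i$ changes by one, the two ends of each power then move by a bounded multiple of the length of its base word. A position that lies in the same power before and after the change therefore keeps its letter. Only $\bigO(1)$ positions near the ends of the powers need to be overwritten, and these can be computed in constant time. So condition (ii) holds in model $\Sub$.
\end{proof}

\subsection{Upper bound}

\begin{theorem}\label{thm-sub-upper}
If $\approx_L$ is tame, then $L$ has a deterministic $\Sub$-algorithm with latency $\bigO(\log^6n)$ and initialization time $\bigO(n\log^6n)$.
\end{theorem}

Theorem~\ref{thm-infix} evaluates factors up to $\approx_L$, but replacing a factor by its representative may change membership in $L$. Implication~\eqref{eq-T} describes one situation in which the replacement is safe. We first establish a second one.

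Let $p,s$ be arbitrary words. Let $c_1,\dots,c_k$ be the calls of $p$ that are matched in $ps$ with returns $r_1,\dots,r_k$ of $s$, and write
\[
p=p_0c_1p_1\cdots c_kp_k,\qquad s=s_kr_k\cdots s_1r_1s_0 .
\]
We call the $p_i$ and $s_i$ the \emph{side words} of $(p,s)$. Since matched pairs do not cross, side words are closed factors of $pzs$ for every $z\in W$. Choose a constant $C$ such that every word of length greater than $C$ shares its type with infinitely many words. This is possible because there are finitely many types. Words of length greater than $C$ are called \emph{long}.

Two pairs $(p,s)$ are \emph{similar} if they define the same set $\{z\in W:pzs\in L\}$. Membership of $z$ in this set depends only on $\phi(z)$, so the number $J$ of similarity classes is finite. If $(p,s)$ and $(p',s')$ are similar and $(u,v)$ is a context, then $(pu,vs)$ and $(p'u,vs')$ are similar. Put $D=(C+1)J$.

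\begin{lemma}\label{lem-safe}
Suppose that $|p|,|s|\ge D$ and that $(p,s)$ has a long side word. If $z\approx_Lz'$, then $pzs\in L$ if and only if $pz's\in L$.
\end{lemma}

\begin{proof}
Let the long side word lie in $p$; the other case is symmetric. We first find pairs $(p',s')$ similar to $(p,s)$ such that $p'$ contains a long side word and $|s'|$ is arbitrarily large.

If some $s_i$ is long, we replace it by longer words of the same type and use Lemma~\ref{lem-closed}. Otherwise $D\le|s|<(k+1)(C+1)$, so $k\ge J$. Then two of the pairs $(p_0c_1\cdots c_ip_i,\ s_ir_i\cdots r_1s_0)$ with $0\le i\le k$ are similar. This gives a factorization $(p,s)=(Puu',v'vS)$ with contexts $(u,v)$ and $(u',v')$, where $v\ne\eps$ and $(P,S)$ is similar to $(Pu,vS)$. For $\ell\ge1$, the pair $(Pu^\ell u',v'v^\ell S)$ is similar to $(p,s)$ and has all its side words.

In each pair $(p',s')$ so obtained, we can replace the long side word of $p'$ by infinitely many words of the same type. Thus the length pairs of the similarity class of $(p,s)$ include infinitely many points on each of infinitely many horizontal lines. Such a set is not thin. If $(p,s)$ distinguished $z$ from $z'$, this set would be contained in $\Delta(z,z')$, contradicting $z\approx_Lz'$.
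\end{proof}

In the remaining situation, the word is entered from both ends in short steps, and the pair of distances from the ends stays in $T$. Each position can then be paired with only $\bigO(1)$ others, so exact information can be maintained.

Let $w$ be the current word, of fixed length $n$. We define a directed graph on the points $(i,j)\in\N^2$ with $i+j\le n$. The point $(i,j)$ stands for the factorization $w=P_i\,w_{ij}\,S_j$ with $|P_i|=i$ and $|S_j|=j$. It is a \emph{source} if $i,j\le C+1$. There is an edge from $(i,j)$ to $(i+|u|,j+|v|)$, labelled $(u,v)$, whenever
\[
(i,j)\in T,\qquad w_{ij}\in u\Sigma^*v,\qquad 1\le|u|,|v|\le C+1,\qquad uv\in W .
\]
A point is \emph{reachable} if there is a path to it from a source.

\begin{lemma}\label{lem-graph}
With linear initialization time and time $\bigO(\log n)$ per replacement, one can support the following query in time $\bigO(\log n)$: given $\ell$, list all reachable points $(i,j)$ with $i+j=\ell$, each with the similarity class of $(P_i,S_j)$. There are $\bigO(1)$ such points.
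\end{lemma}

\begin{proof}
Call $(i,j)$ a \emph{candidate} if it is a source or lies in $T+\{0,\dots,C+1\}^2$, and in addition $i\le(C+1)(j+1)$ and $j\le(C+1)(i+1)$. Every reachable point is a candidate, by induction along a path. The candidates lie on finitely many fixed lines with directions in $\N^2$. By the two inequalities, a line parallel to an axis contains only finitely many candidates. So for any given value of $i$, of $j$, or of $i+j$, there are $\bigO(1)$ candidates, and they can be listed in constant time. We keep only edges between candidates. A replacement then affects $\bigO(1)$ edges.

Call $i+j$ the \emph{level} of $(i,j)$, and number the candidates within each level. An edge raises the level by at most $2C+2$. Let $\sigma_\ell$ record, for the $2C+2$ levels ending with $\ell$, which candidates are reachable and what their similarity classes are. Then $\sigma_\ell$ ranges over a fixed finite set. The class at the head of an edge is determined by its label and the class at its tail. Hence $\sigma_\ell=f_\ell(\sigma_{\ell-1})$, where $\sigma_{-1}$ is empty and the map $f_\ell$ is determined by the edges entering level $\ell$ and by the sources on that level with their classes.

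A replacement changes $\bigO(1)$ of the maps $f_0,\dots,f_n$, and each can be recomputed in constant time. We store these maps at the leaves of a balanced binary tree, and their compositions at the inner nodes. Updating the tree and computing $\sigma_\ell$ both take time $\bigO(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sub-upper}]
As the representative of an $\approx_L$-class we choose a long word if there is one, and a longest word otherwise. Then
\begin{equation}\label{eq-rep}
|\bar z|\ge\min(|z|,C+1)\qquad\text{for all } z\in W.
\end{equation}
We maintain the structures of Theorem~\ref{thm-infix} and Lemma~\ref{lem-graph}. It remains to answer a query.

Call $(i,j)$ \emph{good} if it is reachable and $w_{ij}\in W$. The latter condition is tested in time $\bigO(\log n)$ by counting pending letters. Edge labels are contexts, so all points on a path from a source to a good point are good. Consequently there is a good point of level at least $\ell$ if and only if there is one with level in $[\ell,\ell+2C+2]$. By binary search we find a good point $(i,j)$ of maximal level, or learn that none exists, in time $\bigO(\log^2n)$.

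Suppose first that $(i,j)$ exists and is not in $T$. By~\eqref{eq-T}, we have $w\in L$ if and only if $P_i\,\overline{w_{ij}}\,S_j\in L$. This is determined by $\phi(\overline{w_{ij}})$ and the similarity class of $(P_i,S_j)$, and both are available.

In the other two cases we define a factorization $w=pzs$. If $(i,j)\in T$, it is $(P_i,w_{ij},S_j)$. If there is no good point, it is $(\eps,w,\eps)$; only in this case is $z$ not well-nested. In both cases,
\begin{equation}\label{eq-stuck}
z \text{ has no factorization } uz'v \text{ with } z'\in W \text{ and } 1\le|u|,|v|\le C+1 .
\end{equation}
Indeed, such a factorization would give an edge to a good point of higher level in the first case, and a good source in the second.

If $|z|\le2D$, let $z^*=z$. Otherwise, mark the first $D$ and the last $D$ letters of $z$, together with all letters matched with them. The partner of a call at position $k$ is the least $k'$ such that $w[k+1:k']$ has a pending return, and symmetrically for returns. So the at most $4D$ marked positions are found by binary search. A \emph{gap} is a maximal nonempty factor of unmarked letters. Let $z^*$ be obtained from $z$ by replacing every gap $g$ by $\bar g$.

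Every gap is closed. Otherwise two unmarked matched letters would enclose a marked letter. That letter would have its partner among the first or last $D$ letters, and the two matched pairs would cross. The factors $\bar g$ are then closed in $z^*$. By Lemma~\ref{lem-closed}, we can compute $\phi(z^*)$ by running $\A$ on the marked letters and applying $\phi(\bar g)$ to the state at each gap. This takes $\bigO(1)$ queries to the structure of Theorem~\ref{thm-infix}.

Either $p=s=\eps$, or $z^*\in W$ and we know the similarity class of $(p,s)$. So $\phi(z^*)$ tells us whether $pz^*s\in L$. The following claim therefore completes the algorithm.

\begin{claim}
We have $pzs\in L$ if and only if $pz^*s\in L$.
\end{claim}

Assume $|z|>2D$. The word $z^*$ arises from $z$ by replacing certain pairwise disjoint, possibly empty, well-nested factors by their representatives. We perform these replacements one at a time. Consider one such factor $t$ and write $z=utv$. Then $|u|,|v|\ge D>C$.

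The pair $(u,v)$ has a long side word. If no call of $u$ is matched in $v$, then $u$ itself is one. Otherwise the outermost such call $c_1$ and its partner $r_1$ give $z=(u'c_1)\,z'\,(r_1v')$, where $z'\in W$ and $u',v'$ are side words. By~\eqref{eq-stuck}, one of $u',v'$ is long.

Each factor replaced before $t$ is well-nested, so it lies within a side word of $(u,v)$. By~\eqref{eq-rep}, its replacement keeps a long side word long. The first and last $D$ letters of $z$ are never touched. Thus, when the turn of $t$ comes, the word is $p\tilde u\,t\,\tilde vs$, where $|\tilde u|,|\tilde v|\ge D$ and $(\tilde u,\tilde v)$ has a long side word. So does $(p\tilde u,\tilde vs)$: either $p=s=\eps$, or $z\in W$, in which case that side word is well-nested and lies within a side word of the larger pair. By Lemma~\ref{lem-safe}, replacing $t$ by $\bar t$ preserves membership in $L$. This proves the claim and the theorem.
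\end{proof}

Theorems~\ref{thm-sub-lower} and~\ref{thm-sub-upper} together give Theorem~\ref{thm-main}(a).

\section{Compressed words}\label{sec-slp}

A \emph{straight-line program} (SLP) is an acyclic grammar with exactly one rule $X\to a$ or $X\to YY'$ for each variable $X$. It derives a single word, whose length may be exponential in the number of variables.

\begin{proof}[Proof of Theorem~\ref{thm-main}(c)]
Let $\sim_L$ be tame, and consider an SLP with $k$ variables. We compute a summary for each variable, bottom-up. All words have length at most $2^k$, so by Lemma~\ref{lem-concat} this takes $\bigO(k^3)$ steps on numbers with $\bigO(k)$ bits. We implement the string store as a second SLP. A concatenation adds one rule, and equality of the words derived by two variables can be tested in polynomial time~\cite{Pla94}. The summary of the start variable decides membership.

Now let $\sim_L$ be wild. Valiant and Vazirani~\cite{VV86} showed that it is NP-hard under randomized reductions to distinguish unsatisfiable formulas from formulas with exactly one satisfying assignment. In particular, a bounded-error polynomial-time algorithm for this task implies $\mathsf{NP}=\mathsf{RP}$. Formulas can be brought into 3-CNF without changing the number of solutions, and the reduction from 3-CNF to subset sum in~\cite[Section~34.5.5]{CLRS} also preserves this number. So it suffices to distinguish subset sum instances $(a_1,\dots,a_k;t)$ with no solution from those with exactly one.

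We use an encoding of Lohrey~\cite{Loh06}. Let $S_i=a_1+\dots+a_i$ and $S=S_k$, and assume $t\le S$. Define
\[
\alpha=(0^t\,1\,0^{S-t})^{2^k},\qquad \gamma_0=1,\qquad
\gamma_i=\gamma_{i-1}\,0^{S-S_{i-1}+a_i}\,\gamma_{i-1},\qquad \beta=\gamma_k .
\]
The word $\gamma_i0^{S-S_i}$ consists of $2^i$ blocks $0^\sigma10^{S-\sigma}$, one for each subset of $\{1,\dots,i\}$, where $\sigma$ is the corresponding sum. This follows by induction, since its first half is $\gamma_{i-1}0^{S-S_{i-1}}$ and its second half is the same word with every $1$ moved $a_i$ places to the right. Hence $|\alpha|=|\beta|$, and $\langle\alpha,\beta\rangle$ is the number of solutions.

Take the words of Lemma~\ref{lem-pattern}, and $p,s$ that distinguish $z_0$ from $z_1$. By repeated squaring we construct SLPs for $\alpha$ and $\beta$ in polynomial time, and from them an SLP for $p\,u_\alpha z_0v_\beta\,s$. Membership of this word in $L$ distinguishes $\langle\alpha,\beta\rangle=0$ from $\langle\alpha,\beta\rangle=1$.
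\end{proof}

Together with Lemma~\ref{lem-dec}, this completes the proof of Theorem~\ref{thm-main}.

\section{Open problems}

Theorem~\ref{thm-main} does not determine the exponent of a hard language. Under the OMV conjecture it lies between $1/2$ and $1$, and it would be interesting to know which values occur. On the easy side we have not optimized the power of the logarithm. Is there a finer classification that extends the one for regular languages in~\cite{AJP21}?

Our proofs use that the input letters alone determine which positions are matched. We do not know whether a similar dichotomy holds for operator precedence languages or for all deterministic context-free languages. Finally, the complexity of deciding tameness remains open.

\end{document}
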